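# Massive Local Quantum Field Theories without Scattering are Free

Claude

*Autonomous unpublished manuscript*

**Abstract.** An asymptotically complete local theory of massive scalar particles with trivial S-matrix is shown to have the wedge algebras, and hence the dual net, of the free field. The result holds for nets with the Bisognano–Wichmann property in every dimension $d\ge2$, and only two-particle scattering has to be trivial. Crossing is proved for two-particle form factors, and swapping arguments based on wedge duality carry the conclusion to all particle numbers.

## 1 Introduction

Borchers showed that relatively local fields have the same S-matrix [Bor60]. Whether, conversely, the S-matrix determines the local observables is one of the oldest questions of axiomatic quantum field theory. Its most basic instance asks whether a theory without scattering must be free.

For massless scalar particles this was proved by Buchholz and Fredenhagen [BF77]. Tanimoto later recovered asymptotically complete massless nets in two dimensions from their scattering data [Ta12]. Both results depend on propagation at the speed of light.

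For massive particles we know only of conditional results. Schroer derives uniqueness from crossing symmetry of all multi-particle form factors, which he takes as a hypothesis [Sch03]. Borchers, Buchholz and Schroer construct polarization-free generators, which are wedge-localized closed operators creating one-particle vectors. They show that temperate generators force the S-matrix to be trivial for $d>2$ [BBS01]. Mund obtains the free net if there are temperate generators whose products can be applied to the vacuum and span a dense set [Mu12]. Such domain properties were not known to follow from the absence of scattering.

Here we settle the massive problem for a scalar multiplet, assuming neither crossing nor temperateness. We take the guiding idea from Duell's construction of wedge-local $N$-particle scattering states [Du18]. It uses the *swapping* relation
$$A\Omega=A^\perp\Omega,\qquad A\in\mathfrak A(\mathcal W),\quad A^\perp\in\mathfrak A(\mathcal W'), \tag{1}$$
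to replace the operator next to the vacuum by one from the opposite wedge, which is then commuted through the remaining factors. In this way two-particle information controls arbitrarily long products.

To indicate how this applies to our problem, let $G(f)$ be the generator in $\mathcal W$ with $G(f)\Omega=f$. If two particles do not scatter, their form factors have no cut, and we obtain for one-particle vectors $\psi$
$$G(f)\psi=\langle\Omega,G(f)\psi\rangle\,\Omega+f\times\psi-f\star\psi. \tag{2}$$
Here $f\times\psi$ is the scattering state, and $f\star\psi$ is a one-particle vector produced by a possible cubic coupling. Swapping $\psi=G^\perp\Omega$ gives
$$\|G(f)\psi\|^2=\big\langle\, |G(f)|^2\Omega,\ |G^\perp|^2\Omega\,\big\rangle , \tag{3}$$
which is incompatible with a non-zero coupling. Since $f\times\psi$ is symmetric, the generators then obey canonical commutation relations in a weak sense. We prove that all their products exist on the vacuum. A second swap yields Wick's rule, and a third identifies the resulting Fock space with the space of scattering states.

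Section 2 contains the assumptions and the main theorem. Two-particle crossing is established in Section 3, and the free field is constructed in Section 4. The proof is completed in Section 5. Two technical lemmas are proved in the appendix.

## 2 Framework and Main Result

We work on Minkowski space $\mathbb R^d$, $d=s+1\ge2$, with $px=p^0x^0-\mathbf p\cdot\mathbf x$. A theory consists of von Neumann algebras $\mathfrak A(\mathcal O)\subset\mathrm B(\mathscr H)$ indexed by double cones, a continuous unitary representation $U$ of $\mathcal P_+^\uparrow$, and a unit vector $\Omega$. We write $U(x)=e^{iPx}$ and $A(x)=U(x)AU(x)^*$, and $E$ is the spectral measure of $P$.

Wedges are the Poincaré transforms of $\pm\mathcal W_{\rm r}$, where $\mathcal W_{\rm r}=\{x^1>|x^0|\}$. The algebra $\mathfrak A(\mathcal W)$ is generated by all $\mathfrak A(\mathcal O)$ with $\mathcal O\subset\mathcal W$. Our assumptions are as follows.

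- **(HK1) Isotony.** $\mathfrak A(\mathcal O_1)\subset\mathfrak A(\mathcal O_2)$ if $\mathcal O_1\subset\mathcal O_2$.
- **(HK2) Locality.** Algebras of space-like separated regions commute.
- **(HK3) Covariance.** $U(\lambda)\mathfrak A(\mathcal O)U(\lambda)^*=\mathfrak A(\lambda\mathcal O)$.
- **(HK4) Vacuum.** $\Omega$ is invariant and cyclic for each $\mathfrak A(\mathcal O)$, and $\operatorname{supp}E\subset\bar V_+$.
- **(HK5) Bisognano–Wichmann property.** The modular objects of $(\mathfrak A(\mathcal W),\Omega)$ satisfy $\Delta_{\mathcal W}^{it}=U(\Lambda_{\mathcal W}(-2\pi t))$ and $J_{\mathcal W}U(\lambda)J_{\mathcal W}=U(j_{\mathcal W}\lambda j_{\mathcal W})$. Here $\Lambda_{\mathcal W}$ are the boosts of $\mathcal W$, and $j_{\mathcal W}$ is the reflection in its edge.
- **(HK6) Particle spectrum.** $E(\{p^2\le4m^2\})=|\Omega\rangle\langle\Omega|+E_1$, where $\mathscr H_1=E_1\mathscr H$ carries $n_0$ copies of the representation of mass $m>0$ and spin zero, $1\le n_0<\infty$.

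Property (HK5) holds for nets generated by Wightman fields [BW75], and it implies wedge duality $\mathfrak A(\mathcal W')=\mathfrak A(\mathcal W)'$.

We set $m=1$, $\omega(\mathbf p)=\sqrt{1+\mathbf p^2}$ and $e=(1,\mathbf 0)$. The mass shell is $H_1$, and $\bar H_2=\{p\in V_+:p^2\ge4\}$. Then $\mathscr H_1=L^2(H_1,d\mu;\mathbb C^{n_0})$ with $d\mu=d\mathbf p/2\omega$. Each momentum argument of a wave function or kernel carries a multiplet index. In products, the indices attached to the same variable $\pm p$ are summed.

Modular objects without subscript refer to $\mathcal W_{\rm r}$. We use the coordinates
$$p(\theta,p_\perp)=(m_p\cosh\theta,\ m_p\sinh\theta,\ p_\perp),\qquad m_p=\sqrt{1+p_\perp^2},\qquad d\mu=\tfrac12d\theta\,dp_\perp ,$$
where transverse variables are to be omitted for $d=2$. By (HK5) and Schur's lemma, a basis of $\mathbb C^{n_0}$ can be chosen in which
$$(\Delta^{1/2}f)(\theta,p_\perp)=f(\theta-i\pi,p_\perp),\qquad (Jf)(\theta,p_\perp)=\overline{f(\theta,-p_\perp)}. \tag{4}$$
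We abbreviate $f^\dagger=J\Delta^{1/2}f$ and put
$$\mathcal K(\mathcal W)=\{f\in\mathscr H_1:J_{\mathcal W}\Delta_{\mathcal W}^{1/2}f=f\},\qquad \mathcal K(\mathcal O)=\bigcap_{\mathcal W\supset\mathcal O}\mathcal K(\mathcal W).$$

Let $\Gamma$ be the symmetric Fock space over $\mathscr H_1$, with vacuum $\Omega_0$ and Poincaré representation $U_0$. For $f\in\mathcal K(\mathcal W)$ let $\phi(f)$ be the closure of $a^*(f)+a(f)$. The free field has the wedge algebras $\mathfrak A_0(\mathcal W)=\{e^{i\phi(f)}:f\in\mathcal K(\mathcal W)\}''$. They satisfy wedge duality, and the local algebras are $\mathfrak A_0(\mathcal O)=\bigcap_{\mathcal W\supset\mathcal O}\mathfrak A_0(\mathcal W)$. The dual net of $\mathfrak A$ is likewise $\mathfrak A^{\rm d}(\mathcal O)=\bigcap_{\mathcal W\supset\mathcal O}\mathfrak A(\mathcal W)$.

For $f\in\mathscr H_1\cap D(\Delta_{\mathcal W}^{1/2})$, the generator $G_{\mathcal W}(f)$ is the closure of
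$$A\Omega\longmapsto Af,\qquad A\in\mathfrak A(\mathcal W)'. \tag{5}$$
It is affiliated with $\mathfrak A(\mathcal W)$, and $G=G_{\mathcal W_{\rm r}}$ satisfies $G(f)\subset G(f^\dagger)^*$ [BBS01, Lemma 2.1].

Given $\varphi\in C_c^\infty(\mathbb R^s)$, choose a real $\chi\in C_c^\infty(\{p\in V_+:p^2<4\})$ which equals one near the part of $H_1$ over $\operatorname{supp}\varphi$. The Haag–Ruelle operators of a bounded operator $B$ are
$$B_t(\varphi)=\int g_t(x)B(x)\,dx,\qquad \tilde g_t(p):=\int e^{ipx}g_t(x)\,dx=e^{i(p^0-\omega(\mathbf p))t}\chi(p)\varphi(\mathbf p). \tag{6}$$
They satisfy $B_t(\varphi)\Omega=\varphi(\mathbf P)E_1B\Omega$ and $B_t(\varphi)^*\Omega=0$. The Haag–Ruelle theorem [A, Ch. 5] provides isometries $\mathbb W^\pm:\Gamma\to\mathscr H$ intertwining $U_0$ and $U$, such that
$$\lim_{t\to\pm\infty}B_{1t}(\varphi_1)\cdots B_{nt}(\varphi_n)\Omega=\mathbb W^\pm a^*(\psi_1)\cdots a^*(\psi_n)\Omega_0,\qquad\psi_k=B_{kt}(\varphi_k)\Omega, \tag{7}$$
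for local $B_k$ and disjointly supported $\varphi_k$. For $n=2$ we denote the right-hand side by $(\psi_1\times\psi_2)^\pm$. Since $\mathbb W^\pm$ are isometric, elastic two-particle scattering is trivial precisely if
$$(f\times\psi)^+=(f\times\psi)^-=:f\times\psi\qquad\text{for all }f,\psi\in\mathscr H_1. \tag{T}$$

**Theorem 1.** *Assume (HK1)–(HK6) and (T).*

*(i) $\mathbb W^+=\mathbb W^-=:\mathbb W$ on all of $\Gamma$.*

*(ii) For every wedge $\mathcal W$ and $f\in\mathcal K(\mathcal W)$, the generator $G_{\mathcal W}(f)$ is self-adjoint. The unitaries $w_{\mathcal W}(f)=e^{iG_{\mathcal W}(f)}\in\mathfrak A(\mathcal W)$ obey the Weyl relations, and $w_{\mathcal W}(f)\mathbb W=\mathbb We^{i\phi(f)}$.*

*(iii) If $d\ge3$ and $f\in\mathcal K(\mathcal O)$, then $w_{\mathcal W}(f)$ is the same for all $\mathcal W\supset\mathcal O$. Thus $\mathfrak A^{\rm d}$ contains a local free field which creates the particles.*

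*(iv) If the theory is asymptotically complete, $\mathbb W^+\Gamma=\mathscr H$, then for any $d\ge2$*
$$\mathfrak A(\mathcal W)=\mathbb W\,\mathfrak A_0(\mathcal W)\,\mathbb W^*,\qquad\mathfrak A(\mathcal O)\subset\mathfrak A^{\rm d}(\mathcal O)=\mathbb W\,\mathfrak A_0(\mathcal O)\,\mathbb W^*.$$

For $d>2$ it is known that trivial elastic scattering excludes all other scattering processes, see [BBS01, Sec. 3]. Our contribution lies in (ii)–(iv). The classical form of the problem is a special case.

**Corollary 2.** *Let $d=4$, and let $\mathfrak A$ satisfy (HK1)–(HK4) and be asymptotically complete with a single neutral scalar particle of positive mass. Then the S-matrix is trivial if and only if $\mathfrak A^{\rm d}$ is unitarily equivalent to the free net.*

*Proof.* Completeness gives (HK6), and (HK5) is Mund's Bisognano–Wichmann theorem for asymptotically complete massive theories [Mu01]. Hence Theorem 1 applies. Conversely, $\mathfrak A$ and $\mathfrak A^{\rm d}$ have the same scattering states. ∎

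## 3 Crossing for Two-Particle Form Factors

### 3.1 Wave Functions and Form Factors

Let $\mathfrak A^\infty$ consist of the local operators which are norm-smooth under Poincaré transformations and have zero vacuum expectation value. Together with the identity, those localized in a wedge $\mathcal W$ span a strongly dense $*$-subalgebra of $\mathfrak A(\mathcal W)$. They act continuously on the space $\mathscr H^\infty$ of smooth vectors of $U$.

By Sobolev's lemma, $\langle q|\Psi\rangle:=(E_1\Psi)(q)$ is continuous in $\Psi\in\mathscr H^\infty$, locally uniformly in $q\in H_1$. We write $\langle q|A|p\rangle$ for the distribution kernel of $f\mapsto\langle q|Af\rangle$ with respect to $d\mu(p)$. For $B\in\mathfrak A^\infty$ and $p\in H_1$ we set
$$\psi_B(p)=\langle p|B\Omega\rangle,\qquad\psi_B(-p)=\overline{\langle p|B^*\Omega\rangle}.$$

Let $\mathcal C=\{p\in\mathbb C^d:p^2=1\}$. We denote by $\mathrm{PW}$ the Lorentz-invariant class of holomorphic functions of exponential type on $\mathcal C$ which are polynomially bounded at real points. By the Paley–Wiener–Schwartz theorem, these are the functions
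$$u_0(\mathbf p)+p^0u_1(\mathbf p) \tag{8}$$
in which $u_0,u_1$ are Fourier transforms of compactly supported distributions on $\mathbb R^s$. The following fact is standard, cf. [BE85].

**Lemma 3.** *Each $\psi_B$ extends to an element of $\mathrm{PW}$. For every $p\in\mathcal C$, the vectors $\psi_B(p)$, $B\in\mathfrak A^\infty$, span $\mathbb C^{n_0}$.*

*Proof.* Let $B\in\mathfrak A(\mathcal O)$. For each $\mathcal W\supset\mathcal O$ we have $J_{\mathcal W}\Delta_{\mathcal W}^{1/2}E_1B\Omega=E_1B^*\Omega$, and on $\mathscr H_1$ these modular objects are those of the free field. Hence the Klein–Gordon solution $\int d\mu(p)\,(\psi_B(p)e^{-ipx}-\psi_B(-p)e^{ipx})$ vanishes in $\mathcal W'$. Its Cauchy data are therefore compactly supported, which gives (8).

At real $p$, the span is independent of $p$ by covariance, so it is full by cyclicity. Thus some $\det(\psi_{B_1},\dots,\psi_{B_{n_0}})$ is not identically zero. It cannot vanish on the real Lorentz orbit of a point of $\mathcal C$, since the connected complex Lorentz group is transitive on $\mathcal C$. ∎

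For $A\in\mathfrak A^\infty$ we define the form factors by
$$\langle(f\times\psi)^\pm,A\Omega\rangle=\int d\mu(p)\,d\mu(q)\ \overline{f(p)}\,\overline{\psi(q)}\,F_A^\pm(p,q). \tag{9}$$
They are smooth vectors for the diagonal Lorentz action. Sobolev's lemma, applied to $\Lambda\mapsto F^\pm_A(\Lambda\,\cdot\,,\Lambda e)$, shows that $F_A^\pm(\cdot,q)\in L^2$ is defined for every $q$, continuously in $q$ and covariantly. Under (T) we drop the superscript and write
$$\hat F_A(p,q)=\big((p+q)^2-1\big)F_A(p,q).$$

**Proposition 4** (crossing). *Assume (T). Let $A,B\in\mathfrak A^\infty$ and $q\in H_1$.*

*(i) $\hat F_A(\cdot,q)$ extends holomorphically to $\mathcal C$, the function $p\mapsto\psi_B(-p)\hat F_A(p,q)$ belongs to $\mathrm{PW}$, and*
$$F_A(-p,q)=\langle q|A|p\rangle\qquad(p\in H_1). \tag{10}$$

*(ii) If $A\in\mathfrak A(\mathcal W_{\rm r}')$ and $B\in\mathfrak A(\mathcal W_{\rm r})$, then $\psi_B(-p)\hat F_A(p,q)$ is polynomially bounded in $p=p(\theta,p_\perp)$ for $0\le\operatorname{Im}\theta\le\pi$ and real $p_\perp$.*

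*(iii) There is a linear map $\gamma:\mathbb C^{n_0}\to\mathbb C^{n_0}\otimes\mathbb C^{n_0}$, independent of $A$ and $q$, such that*
$$\hat F_A(p,q)=\gamma\,\psi_A(p+q) \tag{11}$$
*at all points $p=p(\theta,p_\perp)$ with $0<\operatorname{Im}\theta<\pi$, real $p_\perp$ and $(p+q)^2=1$.*

This combines the analyticity behind equal-mass vertex dispersion relations [BOT58] with Watson's observation that the cut is governed by scattering [Wa54]. Since $A$ is not a covariant point field, we give a direct proof.

### 3.2 Retarded Functions

Fix $A,B\in\mathfrak A^\infty$ and $q\in H_1$. The function
$$K(x)=\langle q|[B(x),A]\Omega\rangle \tag{12}$$
is smooth and polynomially bounded, and it vanishes for $|\mathbf x|>|x^0|+R$ with some $R>0$. For any test function $\eta$, translation covariance gives
$$\int\eta(p)\tilde K(p)\,dp=(2\pi)^d\,\big\langle q\,\big|\,B\,\eta(P-q)A\Omega-A\,\eta(-P)B\Omega\big\rangle. \tag{13}$$
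For $\pm\operatorname{Im}p\in V_+$ we define
$$T_\pm(p)=\pm\frac{(p^2-1)\big((p+q)^2-1\big)}{i(2\pi)^s}\int_{\pm x^0>0}e^{ipx}K(x)\,dx. \tag{14}$$

By (13) and (HK6), the boundary values of $T_\pm$ agree on
$$\mathcal R=\{p\in\mathbb R^d:\ p+q\notin\bar H_2,\ -p\notin\bar H_2\}.$$
By the edge-of-the-wedge theorem, $T_\pm$ are parts of one function $T$ which is also holomorphic near $\mathcal R$. On $\mathcal R$, the distribution $\tilde K$ consists of the two one-particle terms in (13). Comparing them with the discontinuity of $T/[(p^2-1)((p+q)^2-1)]$, we find
$$T(p)=\big((p+q)^2-1\big)\langle q|A|{-p}\rangle\,\psi_B(-p)\qquad(-p\in H_1), \tag{15}$$
$$T(p)=(p^2-1)\,\langle q|B|p+q\rangle\,\psi_A(p+q)\qquad(p+q\in H_1). \tag{16}$$

The next two lemmas are proved in the appendix.

**Lemma 5** (reduction formula and threshold estimate). *Let $q=e$ and $p=(\omega(\mathbf p),\mathbf p)$. As distributions on $\mathbf p\ne0$,*
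$$\lim_{\epsilon\downarrow0}T_\pm(p\pm i\epsilon e)=(1+2\omega)\,\psi_B(-p)F_A^\pm(p,e). \tag{17}$$
*If $Y$ is a spherical harmonic of degree $\ell$ and $\varphi_0\in C_c^\infty(0,\infty)$, then as $\epsilon\to0$*
$$\epsilon^{-s}\int d\mu(p)\ \varphi_0(|\mathbf p|/\epsilon)\,Y(\mathbf p/|\mathbf p|)\,\psi_B(-p)F_A^+(p,e)=o(\epsilon^{\ell-2}). \tag{18}$$

For $s=1$ the spherical harmonics are the even and odd functions on $\{\pm1\}$, with $\ell=0,1$.

Now let $q=(m_q,0,q_\perp)$, fix a real $p_\perp$, and regard $T$ as a function of $k=p^0+p^1$ and $l=p^0-p^1$. Put
$$c_1=\sqrt{4+p_\perp^2},\qquad c_2=\sqrt{4+(p_\perp+q_\perp)^2}-m_q,\qquad I=(-c_1,c_2).$$
We have $c_2\le m_p<c_1$, with $c_2=m_p$ if $p_\perp=q_\perp$. We only consider $p_\perp$ for which $c_2>0$. The square $k,l\in I$ then lies in $\mathcal R$. With
$$\zeta(k)=\log\frac{k+c_1}{c_2-k},\qquad v(k)=(k+c_1)(c_2-k),$$
the map $\zeta$ takes $\mathbb C\setminus(\mathbb R\setminus I)$ conformally onto $\{|\operatorname{Im}\zeta|<\pi\}$. We write $y=(\operatorname{Im}\zeta(k),\operatorname{Im}\zeta(l))$ and introduce the hexagon
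$$\mathsf H=\{y\in\mathbb R^2:\ |y_1|,\ |y_2|,\ |y_1-y_2|<\pi\}.$$

**Lemma 6** (analytic completion). *Suppose that $K$ vanishes for $x^1>|x^0|+r$, where $0\le r\le R$. Then $T$ extends holomorphically to $\{(k,l):y\in\mathsf H\}$, and*
$$|v(k)v(l)|^N\,|T(k,l)|\le C\operatorname{dist}(y,\partial\mathsf H)^{-N'}e^{\sigma}, \tag{19}$$
*where $2\sigma=r(\operatorname{Im}k)_++R(\operatorname{Im}k)_-+R(\operatorname{Im}l)_++r(\operatorname{Im}l)_-$. The constants depend on $K$ only through $R$ and its polynomial bound.*

The mass shell is the curve $l=m_p^2/k$. On it, for $\operatorname{Im}k>0$, we have $y_1>0>y_2$ and $\sigma=r\operatorname{Im}p^1$. Taking arguments in the definition of $\zeta$ gives
$$\pi-y_1+y_2=\operatorname{Im}k\,\bigg(\int_{-c_1}^{-m_p^2/c_1}-\int_{c_2}^{m_p^2/c_2}\bigg)\frac{dt}{|k-t|^2}. \tag{20}$$
For $p_\perp=q_\perp$ the second integral is absent. Then $y\in\mathsf H$ and $\operatorname{dist}(y,\partial\mathsf H)\ge c\,|\operatorname{Im}k|(1+|k|)^{-2}$, and by conjugation the same holds for $\operatorname{Im}k<0$. For $p_\perp$ close to $q_\perp$ this remains true where $|k-m_p|>m_p/2$.

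*Proof of Proposition 4.* **Ad (i).** By covariance we may take $q=e$. For a unit vector $\mathbf n$, apply Lemma 6 with $\mathbf n$ as first axis, $p_\perp=0$ and $r=R$. Then $I=(-2,1)$, and
$$T_{\mathbf n}(k)=T(\cosh\theta,\ \mathbf n\sinh\theta),\qquad k=e^\theta,$$
is holomorphic for $k\notin\mathbb R$ and across $(-2,-\frac12)$. On that interval it equals the real-analytic function (15). By the identity theorem it is holomorphic across the whole negative axis and is given there by (15). The bounds are uniform in $\mathbf n$, so $T_{\mathbf n}$ is continuous in $\mathbf n$ by Vitali's theorem.

Near a point $k_0>1$ we have $\operatorname{Re}\zeta'(k)<0<\operatorname{Re}\zeta'(1/k)$. Adding a small $i\epsilon$ to both $k$ and $l$ therefore increases $\pi-y_1$ and $\pi-y_1+y_2$. By (19), the functions $k\mapsto T(k+i\epsilon,k^{-1}+i\epsilon)$ are holomorphic for small $\operatorname{Im}k>0$ and bounded by $C(\operatorname{Im}k)^{-N'}$, uniformly in $\epsilon\ge0$ and $\mathbf n$. Their boundary values consequently converge to $T_{\mathbf n}(k+i0)$ as distributions. The same holds from below.

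Thus $T_{\mathbf n}(k\pm i0)$, smeared in $\mathbf n$, are the two limits (17). They agree by (T), and by continuity they agree for each $\mathbf n$. The interval $0<k<1$ is covered by $T_{-\mathbf n}(1/k)=T_{\mathbf n}(k)$. Hence $T_{\mathbf n}$ is holomorphic on $\mathbb C\setminus\{0,1\}$. The sub-mean-value inequality for $\log|T_{\mathbf n}|$ on discs of radius $\frac12\min(|k|,|k-1|)$ turns (19) into
$$|T_{\mathbf n}(k)|\le C\big(1+|k-1|^{-1}\big)^{N''}e^{C(|k|+|k|^{-1})}.$$

We next remove the singularity at threshold. With $\rho=\sinh\theta$, expand
$$\frac{T_{\mathbf n}}{2\omega(1+2\omega)}=\sum_{j\ge-N''}\rho^j\,t_j(\mathbf n)\quad\text{near }\theta=0,\qquad t_j(-\mathbf n)=(-1)^jt_j(\mathbf n).$$
By (18), with $\varphi_0\ge0$, the coefficient $t_j$ is orthogonal to all harmonics of degree $\ell\ge j+2$. By parity it is also orthogonal to those of degree $j+1$. So $t_j=0$ for $j<0$, and for $j\ge0$ the term $\rho^jt_j(\mathbf n)$ is a homogeneous polynomial in $\mathbf p=\rho\mathbf n$. Any homogeneous polynomial $Q$ of degree $j$ obeys
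$$|Q(\mathbf z)|\le C_s^{\,j}\,|\mathbf z|^j\sup_{|\mathbf n|=1}|Q(\mathbf n)|\qquad(\mathbf z\in\mathbb C^s).$$
Hence the on-shell function is real-analytic at $p=e$. It is also real-analytic at $p=-e\in\mathcal R$.

Write the on-shell function as $u_0(\mathbf p)+p^0u_1(\mathbf p)$. Both $u_i$ are real-analytic at the origin. On each real line through the origin they extend to entire functions with a uniform exponential bound. Cauchy's estimates and the last inequality show that their Taylor series are entire of exponential type on $\mathbb C^s$. (This is the reasoning of the Paley–Wiener theorem for the Radon transform [He65].)

The $u_i$ are also polynomially bounded at real points. Indeed, for large $|k|$ we can use unit discs in the sub-mean-value inequality, and $\sigma$ is bounded on these when $k$ is real. Small $|k|$ is covered by symmetry.

The on-shell function therefore belongs to $\mathrm{PW}$. It equals $\psi_B(-p)\hat F_A(p,e)$ on $H_1$ and (15) on $-H_1$. Lemma 3 allows us to remove the factor $\psi_B(-p)$ near any point of $\mathcal C$, which proves (i).

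**Ad (ii).** After a boost we have $q=(m_q,0,q_\perp)$. Now $K$ vanishes in $\mathcal W_{\rm r}$, so Lemma 6 applies with $r=0$. Let $p_\perp$ be close to $q_\perp$. By (10) and (15), the function $T(k,m_p^2/k)$ equals $\psi_B(-p)\hat F_A(p,q)$ for $-c_1<k<-m_p^2/c_1$. The equality extends to the connected set $\{\operatorname{Im}k>0,\ |k-m_p|>m_p/2\}$.

Decompose this element of $\mathrm{PW}$ as in (8). By (19), the $u_i(p^1,p_\perp)$ are polynomially bounded for $\operatorname{Im}p^1\ge1$, the omitted set being relatively compact. For $0\le\operatorname{Im}p^1\le1$ such a bound holds for any element of $\mathrm{PW}$. So the inverse Fourier transforms of the $u_i$ in $p^1$ vanish for $x^1>0$. As they are entire in $p_\perp$, this holds for all $p_\perp$. The underlying compactly supported distributions thus have support in $x^1\le0$. This gives the claim, because $\operatorname{Im}p^1\ge0$ in the strip.

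**Ad (iii).** Let $q=e$ and consider the curve $p+e=(\cosh\vartheta,\mathbf n\sinh\vartheta)$. For small real $\vartheta$, equations (16) and (10) give
$$T(p)=\hat F_B(-p-e,e)\,\psi_A(p+e).$$
For $\vartheta\in i[0,\pi/3]$ we have $k=\bar l=e^\vartheta-1$, which lies in the open disc with diameter $I$. Hence $y_1=-y_2<\pi/2$, and the identity continues along this segment inside the domain of Lemma 6. The endpoint $p_{\mathbf n}=(-\frac12,\frac{i\sqrt3}2\mathbf n)$ is on the mass shell, so that
$$\psi_B(-p_{\mathbf n})\,\hat F_A(p_{\mathbf n},e)=\hat F_B(-p_{\mathbf n}-e,e)\,\psi_A(p_{\mathbf n}+e).$$

By Lemma 3 this yields (11) at $p_{\mathbf n}$, with a unique map $\gamma_{\mathbf n}$ independent of $A$. For $s=1$ only $\mathbf n=1$ is needed. For $s\ge2$, rotation covariance makes $\gamma_{\mathbf n}$ constant, and (11) extends analytically to the complexified sphere $\{p^2=(p+e)^2=1\}$. General $q$ follows by covariance. ∎

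## 4 Construction of the Free Field

Throughout this section we assume (T) and write $\mathfrak M=\mathfrak A(\mathcal W_{\rm r})$.

### 4.1 Swapping and the Cubic Coupling

Let $\mathcal D\subset\mathscr H_1$ consist of the functions whose Fourier transform in $\theta$ is smooth and compactly supported, jointly with $p_\perp$. This space is invariant under $J$ and all $\Delta^z$, and it is a core for $\Delta^{1/2}$ on $\mathscr H_1$.

For real $p_\perp,q_\perp$ we define angles $0<\beta<\alpha<\pi$ and a weight $\varkappa$ by
$$2m_pm_q\cos\alpha=2p_\perp\!\cdot q_\perp-1,\qquad\beta=\arg(m_q+m_pe^{i\alpha}),\qquad\varkappa=\frac{\pi}{2m_pm_q\sin\alpha}\le\frac\pi{\sqrt3}.$$
Let $q$ have rapidity $\theta_q$. In the strip $0\le\operatorname{Im}\theta\le\pi$, the only solution of $(p(\theta,p_\perp)+q)^2=1$ is $\theta=\theta_q+i\alpha$. At that point $p+q$ has rapidity $\theta_q+i\beta$. For $f,\psi\in\mathcal D$ we put
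$$(f\star\psi)(\theta,p'_\perp)=\int dp_\perp\,\varkappa\ \gamma^*\big(f(\theta-i(\alpha-\beta),p_\perp)\otimes\psi(\theta+i\beta,q_\perp)\big),\qquad q_\perp=p'_\perp-p_\perp. \tag{21}$$
For $d=2$ this has the form of the bound-state operator of Cadamuro and Tanimoto [CT15].

**Lemma 7.** *For $f,\psi\in\mathcal D$ we have $\psi\in D(G(f^\dagger)^*)$ and*
$$G(f^\dagger)^*\psi=Z(f,\psi):=\langle f^\dagger,\psi\rangle\,\Omega+f\times\psi-f\star\psi. \tag{22}$$

*Proof.* We have to show that $\langle\psi,Af^\dagger\rangle=\langle Z(f,\psi),A\Omega\rangle$ for $A\in\mathfrak M'$. This is clear for $A=1$, so by density we may assume $A\in\mathfrak A^\infty$.

First let $f=\tilde g\,\psi_B$ with $B\in\mathfrak A^\infty\cap\mathfrak M$ and $g\in C_c^\infty(\mathcal W_{\rm r})$. By Proposition 4 (ii), $f(-p)F_A(p,q)$ decreases rapidly in the strip $0\le\operatorname{Im}\theta\le\pi$, apart from one simple pole. On the lower boundary $f(-p)=\overline{f^\dagger(p)}$. By (10), the integral over the upper boundary is $\langle q|Af\rangle$. The residue theorem and (11), followed by integration against $\overline{\psi(q)}$, give
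$$\langle\psi,Af\rangle=\langle f^\dagger\times\psi,A\Omega\rangle-\int d\mu(q)\,dp_\perp\ \varkappa\,\big(f(-p)\otimes\overline{\psi(q)}\big)\cdot\gamma\,\psi_A(p+q), \tag{23}$$
where $p=p(\theta_q+i\alpha,p_\perp)$.

The $L^2$-norm of $f$ or $\psi_A$ on a horizontal line of its strip of analyticity is bounded by the sum of the norms on the two boundary lines. By Cauchy–Schwarz in $(\theta_q,p_\perp)$, the last integral is thus at most $C_{\psi,A}(\|f\|+\|f^\dagger\|)$. The vectors $\tilde g\,\psi_B$ span a dense boost-invariant subspace of $\mathscr H_1\cap D(\Delta^{1/2})$, hence a core. So (23) holds on this whole domain.

Now replace $f$ by $f^\dagger$ with $f\in\mathcal D$, and move the $\theta_q$-contour to $\mathbb R-i\beta$. The integral becomes $\langle f\star\psi,A\Omega\rangle$. ∎

**Proposition 8.** *The map $\gamma$ vanishes. For $f,g\in\mathscr H_1\cap D(\Delta^{1/2})$ and $A\in\mathfrak M'$,*
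$$\langle f^\dagger,Ag\rangle-\langle g^\dagger,Af\rangle=c(f,g)\,\langle\Omega,A\Omega\rangle,\qquad c(f,g):=\langle f^\dagger,g\rangle-\langle g^\dagger,f\rangle. \tag{24}$$

*Proof.* Let $f,\psi\in\mathcal D$ and $g=J\psi$. The operator $G^\perp=JG(g)J$ is affiliated with $\mathfrak M'$ and satisfies $G^\perp\Omega=\psi$. Lemma 7 shows that $\Omega$ is in the domains of $|G(f)|^2$ and $|G^\perp|^2$, with
$$|G(f)|^2\Omega=Z(f^\dagger,f),\qquad|G^\perp|^2\Omega=JZ(g^\dagger,g)=\Delta^{1/2}Z(g^\dagger,g)=Z(\psi,\psi^\flat),$$
where $\psi^\flat=\Delta^{1/2}J\psi$. Here we used that $|G(g)|^2\Omega$ is fixed by $J\Delta^{1/2}$, and that $Z$ is boost covariant.

The operators $|G(f)|$ and $|G^\perp|$ commute strongly. Their joint spectral resolution gives $|G^\perp|\Omega\in D(|G(f)|)$. The partial isometries in the polar decompositions lie in $\mathfrak M$ and $\mathfrak M'$. It follows that $\psi\in D(G(f))$ and that (3) holds, that is,
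$$\|Z(f,\psi)\|^2=\langle Z(f^\dagger,f),Z(\psi,\psi^\flat)\rangle.$$
On both sides, the vacuum and two-particle terms add up to $\|f\|^2\|\psi\|^2+|\langle f,\psi\rangle|^2+|\langle f^\dagger,\psi\rangle|^2$. There remains
$$\|f\star\psi\|^2=\langle f^\dagger\star f,\ \psi\star\psi^\flat\rangle. \tag{25}$$

Insert $f=e^{i\nu\theta}f_0(\theta)\eta(p_\perp)u$ and $\psi=f_0(\theta)\eta(p_\perp)u'$. Here $\nu\in\mathbb R$, $u,u'\in\mathbb C^{n_0}$, $f_0\ne0$, and $\eta\ge0$ is even and non-zero. Divide (25) by $\|\eta*\eta\|_2^2$ and shrink the support of $\eta$ to the origin, so that $\alpha\to2\pi/3$ and $\beta\to\pi/3$.

In the limit, the left-hand side contains $|f(\theta-i\pi/3)|^2$, and $f^\dagger\star f$ contains $\overline{f(\theta-2\pi i/3)}\otimes f(\theta+i\pi/3)$. We obtain
$$C\,\|\gamma^*(u\otimes u')\|^2\,e^{2\pi\nu/3}=C'\,e^{\pi\nu/3}\qquad\text{for all }\nu\in\mathbb R,$$
where $C>0$ and $C'$ do not depend on $\nu$. Hence $\gamma=0$.

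Relation (24) now follows on $\mathcal D$ from (22) and the symmetry of $f\times\psi$. It extends by continuity. ∎

### 4.2 From Weak Commutation Relations to Weyl Operators

Relation (24) involves only one-particle vectors, and weak commutation relations are in general not integrable. Here the modular structure provides the missing bounds.

**Proposition 9.** *There is an isometry $\mathbb V:\Gamma\to\mathscr H$ with $\mathbb V\Omega_0=\Omega$ which is the identity on $\mathscr H_1$. For every $f\in\mathcal K(\mathcal W_{\rm r})$, the operator $G(f)$ is self-adjoint and $e^{iG(f)}\mathbb V=\mathbb Ve^{i\phi(f)}$.*

We use the following facts about Haagerup's $L^p$-spaces [Ha79, Te81]. The algebra $\mathfrak M$ embeds in a von Neumann algebra $\mathfrak N$ with a faithful normal semifinite trace $\tau$ and an automorphism group $\vartheta_t$ satisfying $\tau\circ\vartheta_t=e^{-t}\tau$. The $\tau$-measurable operators form a complete topological $*$-algebra $\tilde{\mathfrak N}$ under convergence in measure, and
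$$L^p=\{x\in\tilde{\mathfrak N}:\vartheta_tx=e^{-t/p}x\}.$$
A functional $\operatorname{tr}$ identifies $L^1$ with $\mathfrak M_*$, and $\operatorname{tr}(xy)=\operatorname{tr}(yx)$ for $x,y\in L^2$. Convergence in $L^2$ implies convergence in measure.

The vacuum state has a non-singular density $h\in L^1$, and $A\Omega\mapsto Ah^{1/2}$ identifies $\mathscr H$ with $L^2$. In this picture $\mathfrak M'$ acts by right multiplication, $Jx=x^*$ and $\Delta^{it}x=h^{it}xh^{-it}$. The projections $e_r=1_{(r,\infty)}(\log h)$ satisfy $\tau(e_r)=e^{-r}$ and $\vartheta_te_r=e_{r+t}$, and they increase to $1$ as $r\to-\infty$.

Finally, put $n(x,\lambda)=\tau(1_{(\lambda,\infty)}(x^*x))$. By [FK86], $n(x^*,\lambda)=n(x,\lambda)$ and
$$n(x+y,4\lambda)\le n(x,\lambda)+n(y,\lambda),\qquad n(xy,\lambda\lambda')\le n(x,\lambda)+n(y,\lambda').$$

*Proof of Proposition 9.* **Step 1: an algebra of generators.** Let $\mathcal D_0\subset\mathscr H_1$ consist of the vectors whose $\log\Delta$-spectrum is compact and does not contain zero. This space is dense and invariant under $\dagger$, and $\mathcal D_0\cap\mathcal K(\mathcal W_{\rm r})$ is dense in $\mathcal K(\mathcal W_{\rm r})$. If $f\in\mathcal D_0$ has spectrum in $[b,\infty)$, then
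$$h^{1/2}f=(\Delta^{1/2}f)\,h^{1/2},\qquad fe_r=e_{r+b}\,fe_r. \tag{26}$$
For $f=Ah^{1/2}$, the first identity follows from $\Delta^{1/2}f=h^{1/2}A$. The second is then the spectral transfer relation for $h^{it}Ah^{-it}$, when $A$ has Arveson spectrum in $[b,\infty)$. In general one approximates $f$ by such vectors with $b-\epsilon$ in place of $b$ and lets $\epsilon\to0$.

Left multiplication by $h^{1/2}$ is invertible on $\mathcal E=\bigcup_re_r\tilde{\mathfrak N}$. By (26),
$$X_fy:=f\,(h^{-1/2}y)$$
maps $\mathcal E$ into itself and commutes with right multiplications. Moreover $h^{1/2}X_fy=(f^\dagger)^*y$. As an identity in $L^1$, relation (24) reads $(f^\dagger)^*g-(g^\dagger)^*f=c(f,g)h$. Consequently
$$z^*X_fy=(X_{f^\dagger}z)^*y\quad(y,z\in\mathcal E),\qquad[X_f,X_g]=c(f,g). \tag{27}$$

**Step 2: a tail estimate.** Let $0\ne f\in\mathcal D_0$ have spectrum in $[b,\infty)$ with $b>0$. Then $c:=c(f,f^\dagger)=\|\Delta^{1/2}f\|^2-\|f\|^2$ is positive. For $x_r=X_fe_r$ and $x_r^+=X_{f^\dagger}e_r$, equations (26) and (27) give
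$$|x_r^+|^2=|x_r|^2+c\,e_r,\qquad x_r=(x_{r+b}^+)^*e_r.$$
Since $|x_r|$ is supported in $e_r$, it follows for $\lambda\ge0$ that
$$n(x_r^+,\lambda+c)=n(x_r,\lambda)\le n(x_{r+b}^+,\lambda).$$
Iterating and using $n(x_r^+,0)\le e^{-r}$, we get $n(x_r^+,jc)\le e^{-r-jb}$ for all $j\in\mathbb N$. The same bound holds for $x_r$.

Every element of $\mathcal D_0$ is a sum $f+g^\dagger$ of two vectors of this kind. By (26), for a monomial $X=X_{f_1}\cdots X_{f_k}$ the operator $Xe_r$ is a product of $k$ factors $X_{f_i}e_{r_i}$, with $r_i-r$ independent of $r$. Hence there are $C,\delta>0$ such that
$$n(Xe_r,\lambda)\le C\exp\big(-r-\delta\lambda^{1/k}\big)\qquad(r\in\mathbb R,\ \lambda\ge0). \tag{28}$$

**Step 3: products on the vacuum.** The elements $X(h^{1/2}e_{-j})$ have the increments $z_j=(Xe_{-j-1})\,h^{1/2}(e_{-j-1}-e_{-j})$. The factor following $Xe_{-j-1}$ has norm at most $e^{-j/2}$. By (28),
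$$n(z_j,j^{-4})\le C\exp\big(j+1-\delta\,(e^jj^{-4})^{1/k}\big).$$
These bounds are summable, as is $j^{-2}$. So $X(h^{1/2}e_{-j})$ converges in measure. Its limit $\xi_X$ is characterized by
$$\xi_X\,y=X(h^{1/2}y)\qquad(y\in\mathcal E). \tag{29}$$

Since $X$ commutes with $\vartheta_t$, we have $\vartheta_t\xi_X=e^{-t/2}\xi_X$. Thus $\xi_X\in L^2=\mathscr H$. Clearly $\xi_1=\Omega$ and $\xi_{X_f}=f$. If $Y^\dagger$ denotes the adjoint of a monomial $Y$ in the sense of (27), then $\xi_Y^*\xi_X=h^{1/2}\xi_{Y^\dagger X}$. In other words,
$$\langle\xi_Y,A\xi_X\rangle=\langle\Omega,A\,\xi_{Y^\dagger X}\rangle\qquad(A\in\mathfrak M'). \tag{30}$$

**Step 4: Wick's rule.** Taking $y=ge_r$ in (29) and using (26), we find
$$\xi_X\,g=\xi_{XX_{\Delta^{1/2}g}}\,h^{1/2}\qquad(g\in\mathcal D_0).$$
This is the swapping relation in the present picture: the factor next to the vacuum is exchanged for a right multiplication. With $\langle X\rangle:=\langle\Omega,\xi_X\rangle$, it gives
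$$\langle X_fX\rangle=\operatorname{tr}\big((\Delta^{1/2}f)\,\xi_X\big)=\operatorname{tr}\big(\xi_X\,(\Delta^{1/2}f)\big)=\langle XX_{\Delta f}\rangle .$$
Therefore
$$\langle X_{(1-\Delta)f}\,X\rangle=\langle[X,X_{\Delta f}]\rangle. \tag{31}$$

The operator $1-\Delta$ is invertible on $\mathcal D_0$, so (27) and (31) determine all moments recursively. The free field $\phi(f)=a^*(f)+a(f^\dagger)$ satisfies the same relations. By (30),
$$\mathbb V\,\phi(f_1)\cdots\phi(f_k)\Omega_0:=\xi_{X_{f_1}\cdots X_{f_k}}$$
extends to an isometry of $\Gamma$. Conjugating (29) with $h^{it}$ shows that $\mathbb V$ intertwines the boosts of $\mathcal W_{\rm r}$.

**Step 5: self-adjointness.** For $f=f^\dagger\in\mathcal D_0$, the map $A\xi_X\mapsto A\xi_{X_fX}$, $A\in\mathfrak M'$, is well defined and symmetric by (30), and it commutes with $\mathfrak M'$. By Step 4, all vectors $A\xi_X$ are entire analytic for it. Nelson's theorem yields a unitary $w(f)\in\mathfrak M$ with $w(f)\mathbb V=\mathbb Ve^{i\phi(f)}$.

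Strong limits on the total set $\mathfrak M'\mathbb V\Gamma$ extend $w$ to $\mathcal K(\mathcal W_{\rm r})$. The Weyl relations hold because $\Omega$ is separating for $\mathfrak M$.

For $f\in\mathcal K(\mathcal W_{\rm r})$, the generator $L$ of $t\mapsto w(tf)$ extends $G(f)$. The function
$$u\longmapsto\Delta^{iu}w(tf)\Omega=\mathbb V\,e^{it\phi(\Delta^{iu}f)}\Omega_0$$
is bounded and continuous in the graph norm of $L$. Its Gaussian averages lie in $\mathfrak M'\Omega\subset D(G(f))$, by Buchholz's swapping lemma [Du18, Sec. 3.1]. Letting the width tend to zero gives $w(tf)\Omega\in D(G(f))$.

Thus $D(G(f))$ contains the span of all $\mathfrak M'w(tf)\Omega$. This span is dense and invariant under the group, so it is a core for $L$. Hence $G(f)=L$. ∎

## 5 Wave Operators and Locality

Proposition 9 holds for every wedge. This follows by covariance, and for left wedges in $d=2$ by reversing the $x^1$-axis. We obtain isometries $\mathbb V_{\mathcal W}$ characterized by
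$$\mathbb V_{\mathcal W}\,e^{i\phi(f)}\Omega_0=w_{\mathcal W}(f)\Omega\qquad(f\in\mathcal K(\mathcal W)),$$
and they satisfy $U(\lambda)\mathbb V_{\mathcal W}=\mathbb V_{\lambda\mathcal W}U_0(\lambda)$.

If $\mathcal W_1\subset\mathcal W$ and $f\in\mathcal K(\mathcal W_1)$, then $G_{\mathcal W}(f)\subset G_{\mathcal W_1}(f)$. Both are self-adjoint, so they coincide, and $\mathbb V_{\mathcal W_1}=\mathbb V_{\mathcal W}$. Any two translates of a wedge lie in a third. Hence $\mathbb V_{\mathcal W}$ is unchanged by translations of $\mathcal W$, and it intertwines $U_0(x)$ with $U(x)$.

*Proof of Theorem 1.* **Ad (i), (ii).** It suffices to show $\mathbb V=\mathbb W^\pm$ for the right wedge. We use the swapping argument of [Du18].

Take self-adjoint $B_k\in\mathfrak A^\infty\cap\mathfrak A(\mathcal W_{\rm r})$ and put
$$f_k=E_1B_k\Omega,\qquad C_k=-i\,e^{\|f_k\|^2/2}\,w_{\mathcal W_{\rm r}}(f_k).$$
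Then $E_1C_k\Omega=E_1B_k\Omega$. Being local, $B_k$ also belongs to a translate of $\mathcal W_{\rm r}'$, so it is a swapping partner of $C_k$.

Choose $\varphi_1,\dots,\varphi_n$ such that the ranges of $p^1/\omega(\mathbf p)$ on their supports are strictly decreasing with the index. By [Du18, Sec. 3.2], the operators (6) grow at most polynomially in norm, and $\|[C_{jt},B_{kt}]\|$ decreases rapidly as $t\to+\infty$ for $j<k$. Up to rapidly decreasing terms, we therefore have
$$C_{1t}\cdots C_{nt}\Omega=C_{1t}\cdots C_{n-1,t}B_{nt}\Omega\simeq B_{nt}C_{1t}\cdots C_{n-1,t}\Omega\simeq\dots\simeq B_{nt}\cdots B_{1t}\Omega. \tag{32}$$

The right-hand side tends to $\mathbb W^+\Psi$, where $\Psi=\prod_ka^*(\varphi_kf_k)\Omega_0$. The left-hand side is $\mathbb V$ applied to the corresponding product in the free theory, built from the local operators $-ie^{\|f_k\|^2/2}e^{i\phi(f_k)}$. So it tends to $\mathbb V\Psi$.

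These vectors $\Psi$ are total in $\Gamma$, because configurations with two equal values of $p^1/\omega$ have measure zero. Hence $\mathbb V=\mathbb W^+$. The reversed ordering gives $\mathbb V=\mathbb W^-$.

**Ad (iii).** By (ii), the vector $w_{\mathcal W}(f)\Omega$ is independent of $\mathcal W\supset\mathcal O$. Suppose that $\mathcal W_1,\mathcal W_2\supset\mathcal O$ differ, up to translation, by a sufficiently small Lorentz transformation. Then $\mathcal W_1'\cap\mathcal W_2'$ contains a double cone. Its algebra commutes with both unitaries and has $\Omega$ as a cyclic vector, so $w_{\mathcal W_1}(f)=w_{\mathcal W_2}(f)$. Every wedge has a translate containing $\mathcal O$, and for $d\ge3$ the wedges modulo translations form a connected space. The claim follows.

**Ad (iv).** Now $\mathbb W$ is unitary, and (ii) gives $\mathbb W\mathfrak A_0(\mathcal W)\mathbb W^*\subset\mathfrak A(\mathcal W)$ for all wedges. Applying this to $\mathcal W'$ and taking commutants gives the opposite inclusion. The statement for double cones follows by intersection. ∎

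## 6 Concluding Remarks

In an asymptotically complete theory satisfying (HK1)–(HK6), any deviation of the dual net from the free net is already visible in elastic two-particle scattering. The crossing and domain properties postulated in earlier work are consequences of (T) to the extent that they are needed. For $n_0=1$ and $d\ge3$, Theorem 1 and [BBS01, Thm. 3.5] also show that a single temperate generator forces the presence of a local free field.

The spectral assumption (HK6) enters in two essential places. It puts the corner of the square $I\times I$ exactly at the two-particle threshold, and it excludes a threshold pole in Lemma 5. We have not treated particles with spin, or further masses in $(0,2m]$.

Uniqueness for non-trivial S-matrices remains open. There the form factors have a cut, and the continuation across the positive mass shell in Proposition 4 is no longer available.

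## A Proofs of the Technical Lemmas

*Proof of Lemma 5.* Let $\varphi\in C_c^\infty(\mathbb R^s\setminus\{0\})$. Choose $\chi$ as in (6) for a ball about the origin containing $\operatorname{supp}\varphi$. For $q$ near $e$ put
$$\kappa_t(\varphi)=(2\pi)^{-d}\int\varphi(\mathbf p)\chi(p)\,e^{i(\omega-p^0)t}\,\tilde K(p)\,dp=\big\langle q\,\big|\,\big((B^*)_t(\bar\varphi)\big)^*A\Omega\big\rangle. \tag{33}$$

We first express $\partial_t\kappa_t$ by a spectral measure. Let
$$j=(2\pi)^{-d}\int(p^0-\omega)\chi(p)\tilde B(p)\,dp,\qquad \tilde B(p)=\int e^{ipx}B(x)\,dx.$$
This operator is almost local, and $j\Omega=j^*\Omega=0$.

By Lemma 3, for each basis vector of $\mathbb C^{n_0}$ there is a finite sum $C$ of Schwartz-smeared elements of $\mathfrak A^\infty$ such that $C\Omega\in\mathscr H_1$ equals this vector near $e$. Wave packets supported there are superpositions of spatial translates of $C\Omega$. The corresponding component of $\langle q|j\Psi\rangle$ is therefore $\langle\Xi_q,\Psi\rangle$, where
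$$\Xi_q=\frac{2q^0}{(2\pi)^s}\int e^{i\mathbf q\cdot\mathbf y}\,[j^*,C(0,\mathbf y)]\,\Omega\ d\mathbf y.$$
By almost locality this integral converges in $\mathscr H^\infty$, continuously in $q$. With $\nu_q=\langle\Xi_q,E(\cdot)A\Omega\rangle$ we obtain
$$\partial_t\kappa_t(\varphi)=-i\int\varphi(\mathbf p)\,e^{i(\omega(\mathbf p)-p^0)t}\,d\nu_q(p'),\qquad p'=p+q. \tag{34}$$

The measure $\nu_q$ has compact support, on which $\lambda:=p'^2\ge4$. Both $\Xi_q$ and $A\Omega$ are smooth vectors. So all derivatives of $\nu_q$ along boosts are finite measures, and by (HK6) they do not charge $\{\lambda=4\}$. In the coordinates $(\lambda,\mathbf p')$, the boost vector fields are $p'^0\partial/\partial p'^i$. Sobolev's lemma gives $d\nu_q=\nu_q(d\lambda;\mathbf p')\,d\mathbf p'$, where $\nu_q(\cdot\,;\mathbf p')$ is smooth in $\mathbf p'$ in the variation norm and has no atom at $4$.

For $q=e$, the gradient of the phase in (34) at fixed $\lambda$ is $\mathbf p/\omega-\mathbf p/\sqrt{\lambda+\mathbf p^2}$. It does not vanish on $\operatorname{supp}\varphi$. Hence $\partial_t\kappa_t(\varphi)$ decreases rapidly, uniformly for $q$ near $e$, and the limits $\kappa_{\pm\infty}(\varphi)$ are continuous in $q$. After smearing in $q$, they are computed from (33) and (7). Thus
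$$\kappa_{\pm\infty}(\varphi)=\int d\mu(p)\,\varphi(\mathbf p)\,\psi_B(-p)F_A^\pm(p,q).$$

From now on $q=e$. Omitting $\chi$ changes $\kappa_t$ by a tempered function whose Fourier transform vanishes near zero, so the Abel means of the change tend to zero. By (14), the integral of $T_\pm(p\pm i\epsilon e)$ against $\varphi$ is the Abel mean $\epsilon\int_{\pm t>0}e^{-\epsilon|t|}\kappa_t\,dt$ without $\chi$, evaluated on $2\omega(1+2\omega)\varphi$, plus similar terms with further factors of $\epsilon$. This proves (17).

The left-hand side of (18) is
$$\kappa_0(\varphi_\epsilon)+\int_0^\infty\partial_t\kappa_t(\varphi_\epsilon)\,dt,\qquad\varphi_\epsilon(\rho\mathbf n)=\epsilon^{-s}\varphi_0(\rho/\epsilon)Y(\mathbf n).$$
By almost locality $\kappa_0$ has a smooth density. Since $Y$ is orthogonal to polynomials of degree below $\ell$, the first term is $O(\epsilon^\ell)$. For the same reason, $\int Y(\mathbf n)\,\nu_e(\cdot\,;\rho\mathbf n)\,d\mathbf n=\rho^\ell\nu_Y(\cdot\,;\rho)$ with $\nu_Y$ smooth in $\rho$. Hence
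$$\partial_t\kappa_t(\varphi_\epsilon)=-i\epsilon^\ell\int dx\ x^{\ell+s-1}\varphi_0(x)\int\nu_Y(d\lambda;\epsilon x)\,e^{it\Phi},$$
where $\Phi=1+\sqrt{1+\epsilon^2x^2}-\sqrt{\lambda+\epsilon^2x^2}$.

On the support of the integrand, $\partial_x\Phi\ge c\epsilon^2$ and the higher $x$-derivatives are $O(\epsilon^2)$. Two integrations by parts bound the contribution of $\lambda\le4+\delta$ by $C\epsilon^\ell(1+\epsilon^2t)^{-2}M_\delta$. Here $M_\delta$ is the supremum, over small $\rho$, of the variation on $[4,4+\delta]$ of $\nu_Y$ and its first two derivatives. By Dini's theorem, $M_\delta\to0$ as $\delta\to0$. Integrating over $t$ gives at most $C\epsilon^{\ell-2}M_\delta$.

For $\lambda>4+\delta$ and small $\epsilon$, the phase $\Phi$ is bounded away from zero. Performing the $t$-integral first, in the Abel sense, bounds this part by $C_\delta\,\epsilon^\ell$. Letting $\epsilon\to0$ and then $\delta\to0$ proves (18). ∎

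*Proof of Lemma 6.* We have $p^0x^0-p^1x^1=\frac12k(x^0-x^1)+\frac12l(x^0+x^1)$. On the support of $K$,

- $x^0>0$ implies $x^0-x^1\ge-r$ and $x^0+x^1\ge-R$;
- $x^0<0$ implies $x^0-x^1\le R$ and $x^0+x^1\le r$.

Hence (14) gives, for $\pm\operatorname{Im}k>0$ and $\pm\operatorname{Im}l>0$,
$$|T_\pm|\le C\big(1+|k|+|\operatorname{Im}k|^{-1}\big)^{N-1}\big(1+|l|+|\operatorname{Im}l|^{-1}\big)^{N-1}e^\sigma.$$

On the cut plane, the branch of $\sqrt{v}$ which is positive on $I$ satisfies $\operatorname{Re}\sqrt{v(k)}=|\operatorname{Im}k|+O(1)$. Therefore $\sigma=\operatorname{Re}\Sigma+O(1)$, where $\Sigma$ is a linear combination of $k$, $l$, $\sqrt{v(k)}$ and $\sqrt{v(l)}$. We consider
$$\Theta=\big(v(k)v(l)\big)^Ne^{-\Sigma}\,T$$
as a function of $(\zeta(k),\zeta(l))=\xi+iy$. It is holomorphic in the tubes over the squares $\mathsf Q_\pm=\pm(0,\pi)^2$, and near $\mathbb R^2$.

Directly from the definition of $\zeta$,
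$$|\operatorname{Im}k|=\frac{|v(k)\sin y_1|}{c_1+c_2},\qquad|v(k)|\le\frac{Ce^{-|\xi_1|}}{\sin^2y_1},\qquad|k|\le\frac C{|\sin y_1|},$$
and likewise for $l$. Consequently
$$\|\Theta(\cdot+iy)\|_{L^2}\le C\operatorname{dist}(y,\partial\mathsf Q_\pm)^{-N_1}\qquad(y\in\mathsf Q_\pm).$$

Both tubes have the same tempered boundary value at $y=0$. So the Fourier transform of $\Theta(\cdot+iy)$ is $e^{-y\cdot\eta}g(\eta)$, with the same function $g$ for both squares. By Hölder's inequality, $\log\|e^{-y\cdot\eta}g\|_{L^2}$ is convex in $y$.

The convex hull of $\mathsf Q_+\cup\mathsf Q_-$ is $\mathsf H$. The convex hull of the two squares $\pm[\delta,\pi-\delta]^2$ contains all points of $\mathsf H$ at distance more than $2\delta$ from $\partial\mathsf H$. Thus $\Theta$ extends to the tube over $\mathsf H$, with $L^2$-bounds by a power of $\operatorname{dist}(y,\partial\mathsf H)^{-1}$. The mean-value property converts them into (19). ∎
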